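\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Self-similar sets with large visible parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The visible part $V_\theta F$ of a compact set $F\subset\mathbb{R}^d$ consists of the points of $F$ that can be seen from infinity in direction $\theta$. The visibility conjecture predicts that if $\dim_H F\geq d-1$ then $\dim_H V_\theta F=d-1$ for almost all $\theta$. It was recently disproved for general compact sets, but has remained open for self-similar sets. We show that it is false for these too: for each $d\geq 4$ there is a self-similar set $F\subset\mathbb{R}^d$ with $\dim_H V_\theta F\geq d-1+\frac1{200}$ for every direction $\theta$. The same bound holds for the part of $F$ visible from any sufficiently distant point. The defining system is finite and has overlaps.
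\end{abstract}

\section{Introduction}

An opaque body in $\mathbb{R}^d$ with smooth boundary shows a distant observer a surface of dimension $d-1$. Whether a fractal can show more has been studied since the work of J\"arvenp\"a\"a, J\"arvenp\"a\"a, MacManus and O'Neil \cite{jjmo}. The observer may be placed either at infinity or at a point of $\mathbb{R}^d$, and we treat both cases.

\begin{defn}
Let $F\subset\mathbb{R}^d$ be compact. The \emph{visible parts} of $F$ from the direction of a non-zero vector $\theta$, and from a point $z\notin F$, are
\[
V_\theta F=\{x\in F: x+h\theta\notin F\text{ for all }h>0\},\quad
V^zF=\big\{x\in F:[x,z]\cap F=\{x\}\big\}.
\]
\end{defn}

Write $\dim_H$ for Hausdorff dimension and $\mathrm{proj}_\theta$ for orthogonal projection along $\theta$. The sets $F$ and $V_\theta F$ have the same projection, so a lower bound for the dimension of visible parts comes from the theorem of Marstrand and Mattila, see \cite{mattila}.

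\begin{thm}
If $F\subset\mathbb{R}^d$ is a Borel set then $\dim_H\mathrm{proj}_\theta F=\min\{\dim_HF,\,d-1\}$ for almost all $\theta$.
\end{thm}

The visibility conjecture asserted that this lower bound is the true value for almost all $\theta$, see \cite[Problem 11]{matsurvey}, \cite[Conjecture 1.3]{ff} and \cite{seventy}. For general compact sets the matter is now settled. Following bounds of Orponen \cite{orp1} and D\k{a}browski \cite{dab}, Orponen and Rutar \cite{or} proved that almost all visible parts of a plane set have dimension at most $\frac32$, and He, Jian and Liang \cite{hjl} deduced the bound $d-\frac12$ in $\mathbb{R}^d$. Orponen \cite{orp2} disproved the conjecture by constructing a plane set which attains $\frac32$. His set is highly irregular, with new structure inserted at each of infinitely many scales, and the case of self-similar sets remained open.

\begin{conj}\label{conj}
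If $F\subset\mathbb{R}^d$ is self-similar and $\dim_HF\geq d-1$, then $\dim_HV_\theta F=d-1$ for almost all $\theta$.
\end{conj}

The known results all support this. Certain connected plane self-similar sets were treated in \cite{jjmo}. Falconer and Fraser \cite{ff} proved the conjecture for plane sets, with arbitrary rotations, which satisfy the convex open set condition and whose projections are all intervals. J\"arvenp\"a\"a, J\"arvenp\"a\"a, Suomala and Wu \cite{jjsw} worked in $\mathbb{R}^d$, with finite rotation groups, the weak separation condition and a milder hypothesis on the projections. There are related results for self-affine sets \cite{rossi} and fractal percolation \cite{perc}, and improved upper bounds for Ahlfors regular sets \cite{dab,lt}.

Here we show that Conjecture \ref{conj} is false for every $d\geq4$. For our example the conclusion fails in every direction, by an amount independent of the direction.

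\section{Main results}

By an iterated function system (IFS) we mean a finite family of contracting similarities of $\mathbb{R}^d$. Its attractor is the unique non-empty compact set $F$ which is the union of its images under these maps, and such a set is called \emph{self-similar}, see \cite{falconer}. No separation condition is part of the definition.

\begin{thm}\label{main}
For every $d\geq4$ there is a self-similar set $F\subset\mathbb{R}^d$ such that
\[
\dim_HV_\theta F\geq d-1+\tfrac1{200}
\]
for all directions $\theta$.
\end{thm}

In particular $\dim_HF>d-1$, which gives the following.

\begin{cor}
Conjecture \ref{conj} is false for every $d\geq4$.
\end{cor}

The same set serves for observers at a finite distance.

\begin{thm}\label{points}
The set $F$ constructed for Theorem \ref{main} satisfies
\[
\dim_HV^zF\geq d-1+\tfrac1{200}
\]
for all points $z$ outside some ball.
\end{thm}

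The idea is as follows. The maps of the IFS are sorted into classes placed at different heights along the $x_4$-axis. A nearly horizontal line can only meet pieces of $F$ whose codings follow, for a long time, one sequence of classes. This allows a single IFS to imitate a construction which changes from scale to scale. At each stage of that construction, overlapping rotations spin a slightly tilted product of Cantor sets about the axis, producing a stack of very flat perforated cones. In the plane of the Cantor sets, a line tangent to one of the cones appears as a parabola, and the digits are chosen so that this parabola misses the product. The pieces at the point of tangency see the line at a still smaller angle, so the process can be repeated. In suitable units of dimension, the tangency and the perforations cost $\frac32$ and the stack gains $1+s$, where $s>\frac12$ is the exponent of a set of integers without square differences.

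Several ingredients come from elsewhere. The set of integers is Ruzsa's \cite{ruzsa}. Such sets were combined with tangents to parabolas, to build point--line configurations, by Hunter, Pohoata, Verstraete and Zhang \cite{hpvz} and Pohoata \cite{poh}. Gaining dimension from thin pieces aligned with unobstructed lines is also a feature of \cite{orp2}. Overlapping rotations with a spectral gap were used by Baker, Fraser and M\'ath\'e \cite{bfm} to produce large inhomogeneous self-similar sets. Our small tilts come from parameters chosen by successive approximation, in the spirit of \cite{baker,bk}.

\section{Proofs}

Fix $d\geq4$. We write $e_1,\dots,e_d$ for the standard basis, $\bar x=(x_1,x_2,x_3)$ for $x\in\mathbb{R}^d$, and $\|\cdot\|$ for the operator norm. Constants implied by $O(\cdot)$ depend only on $d$. We start with Ruzsa's set \cite{ruzsa}. Throughout,
\[
s=\log10/\log25=0.715\ldots
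\]

\begin{lma}\label{squares}
If $M$ is a power of $5$, there is a set $Q\subset\{0,\dots,M^2-1\}$ with $M^{2s}$ elements, no two of which differ by a non-zero square.
\end{lma}

\begin{proof}
Take the integers whose base $5$ digits in positions $0,2,4,\dots$ are $0$ or $2$. If two of them differ by a non-zero square, the lowest position at which their digits differ is even, and the difference of these digits is a square modulo $5$. But $\pm2$ are not squares modulo $5$.
\end{proof}

Our rotations come from the following theorem of Lubotzky, Phillips and Sarnak \cite{lps}, the only deep result that we use.

\begin{thm}\label{lpsthm}
Let $p\equiv1\pmod4$ be prime, and let $\mathcal{R}_1\subset SO(3)$ be the set of $p+1$ rotations induced by the integer quaternions $q$ with $|q|^2=p$ and positive odd real part. Then $\mathcal{R}_1$ consists of free generators of a free group together with their inverses, and the operator $f\mapsto\sum_{R\in\mathcal{R}_1}f\circ R$ has norm at most $2\sqrt p$ on the functions of mean zero in $L^2(S^2)$.
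\end{thm}

Let $\mathcal{R}_T$ be the set of products of $T$ elements of $\mathcal{R}_1$, that is, of reduced words of lengths $T,T-2,\dots$, and put $N=p^T$. The operators $H_Tf=\sum_{R\in\mathcal{R}_T}f\circ R$ satisfy the Chebyshev recursion $H_{T+1}=H_1H_T-pH_{T-1}$. Hence
\begin{equation}\label{hecke}
N\leq\#\mathcal{R}_T\leq2N,\qquad \|H_Tf\|_2\leq(T+1)N^{1/2}\|f\|_2
\end{equation}
for $f\in L^2(S^2)$ of mean zero. The same holds in $L^2(SO(3))$, since every irreducible representation of $SO(3)$ occurs in $L^2(S^2)$. Elements of $\mathcal{R}_T$ are induced by integer quaternions of length $N^{1/2}$, so distinct elements satisfy $\|R-R'\|\geq N^{-1/2}$. We write $\sigma$ for the invariant probability measure on $S^2$ or $SO(3)$.

We need two consequences. The first is a standard one, compare \cite{hrc}, with some added control on partial products.

\begin{lma}\label{approx}
There is a finite set $\mathcal{G}\subset SO(3)$, containing the identity $I$, with the following property. If $W\in SO(3)$, $\|W-I\|\leq\frac1{200}$ and $0<\rho\leq\frac1{200}$, there are $G_1,\dots,G_k\in\mathcal{G}$, with $k=O(\log(1/\rho))$, such that $\|G_1\cdots G_k-W\|\leq\rho$ and $\|G_1\cdots G_i-I\|\leq\frac1{100}$ for all $i\leq k$.
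\end{lma}

\begin{proof}
Take $p=5$ and let $\mathcal{B}\subset SO(3)$ be the ball of radius $\rho/2$ about $I$. By (\ref{hecke}), $R\mathcal{B}$ meets $W\mathcal{B}$ for some $R\in\mathcal{R}_k$ once $5^{k/2}\sigma(\mathcal{B})>k+1$, which holds for some $k=O(\log(1/\rho))$. Then $\|R-W\|\leq\rho$. Write $R=R_1\cdots R_k$ with $R_i\in\mathcal{R}_1$. Fix a finite $\frac1{100}$-dense set $\mathcal{C}\subset SO(3)$ containing $I$, and let $\mathcal{G}=\{I\}\cup\mathcal{C}^{-1}\mathcal{R}_1\mathcal{C}$. Choose $C_i\in\mathcal{C}$ with $C_0=C_k=I$ and $\|R_1\cdots R_iC_i-I\|\leq\frac1{100}$, and put $G_i=C_{i-1}^{-1}R_iC_i$.
\end{proof}

The second will let us select pieces of $F$ which escape the overlaps. A \emph{band of width $\omega$} is a set $\{\nu\in S^2:\alpha\leq\nu\cdot e\leq\alpha+\omega\}$ with $e\in S^2$ and $[\alpha,\alpha+\omega]\subset[-1,1]$; its measure is $\omega/2$. Given $\eta>0$ and $A,B\in SO(3)$, call $R\in A\mathcal{R}_TB$ \emph{isolated} if $|Re_3-R'e_3|>N^{-1/2-\eta}$ for every other $R'\in A\mathcal{R}_TB$.

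\begin{lma}\label{isolated}
Fix $p$, $\eta>0$ and an integer $J\geq2/\eta$. There are rotations $A_1,B_1,\dots,A_J,B_J$ such that the following holds for all large $T$. For every band $\Gamma$ of width $\omega\geq N^{-1/10}$ there is a $j$ such that at least $\omega N/32$ isolated elements $R$ of $A_j\mathcal{R}_TB_j$ have $Re_3\in\Gamma$.
\end{lma}

\begin{proof}
Discretising $e$, $\alpha$ and $\omega$ at scale $N^{-1/5}$ gives $O(N^{4/5})$ test bands, of widths at least $\frac12N^{-1/10}$, such that each band in the statement contains a test band of at least half its width. Let $\Gamma$ be a test band, of width $\omega$. Let $\Gamma'$ be its middle third and let $C$ be the cap of radius $\omega/3$ about a point $\nu\in S^2$. If $RC$ meets $\Gamma'$ then $R\nu\in\Gamma$, so by (\ref{hecke}), for large $T$,
\[
\#\{R\in\mathcal{R}_T:R\nu\in\Gamma\}\geq\sum_{R\in\mathcal{R}_T}\frac{\sigma(RC\cap\Gamma')}{\sigma(C)}
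\geq\frac{\omega N}6-O\Big(\frac{TN^{1/2}}{\omega^{1/2}}\Big)\geq\frac{\omega N}8 .
\]
This applies to every rotated copy of $\Gamma$, so for all $A,B$ at least $\omega N/8$ elements of $A\mathcal{R}_TB$ send $e_3$ into $\Gamma$.

Applying (\ref{hecke}) to the indicator function of a ball of radius $2\rho$ in $SO(3)$ shows that $O(N^2\rho^3+T^2N)$ pairs in $\mathcal{R}_T$ satisfy $\|R-R'\|\leq\rho$. Summing over dyadic $\rho\geq N^{-1/2}$,
\[
\sum_{R\neq R'}\|R-R'\|^{-2}=O(T^2N^2).
\]
Now choose $A$ and $B$ independently with distribution $\sigma$. For a unit vector $\nu$ at angle $\psi$ to the axis of $R^{-1}R'$ we have $|R\nu-R'\nu|=\|R-R'\|\sin\psi$. So $|RBe_3-R'Be_3|\leq r$ with probability at most $r^2\|R-R'\|^{-2}$, and the expected number of non-isolated elements is $O(T^2N^{1-2\eta})$. Isolation does not depend on $A$, so the expected number of these which send $e_3$ into $\Gamma$ is $O(\omega T^2N^{1-2\eta})$. By Markov's inequality this number exceeds $\omega N/16$ with probability at most $N^{-\eta}$, for large $T$. For $J$ independent pairs $(A_j,B_j)$, the probability that all of them fail for some test band is $O(N^{4/5-2})$. This is summable in $T$, and the Borel--Cantelli lemma completes the proof.
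\end{proof}

We now fix the parameters. First choose $\eta>0$ small in terms of $d$, with $1/\eta$ an integer. Then choose a power $K$ of $5$, large in terms of $d$ and $\eta$, and put
\[
M=K^{1/\eta},\quad\lambda=(KM)^{-2},\quad u=K\lambda,\quad J=2/\eta,\quad L=\lceil\log K\rceil .
\]
Thus $uM^2=1/K$ and $M^2=\lambda^{-1/(1+\eta)}$. Take a prime $p\geq\lambda^{-2/\eta}$ with $p\equiv1\pmod 4$, and take $Q$, $\mathcal{G}$ and $A_j,B_j$ from the lemmas above. The digit sets
\[
\mathcal{D}=u\{0,\dots,M^2-1\},\qquad\mathcal{D}_1=\sqrt u\,\{0,\dots,M-1\},\qquad\mathcal{D}_2=uQ
\]
are $u$-separated subsets of $[0,K^{-1/2}]$. We let $\mathcal{R}_T$, $A_j$ and $B_j$ act on the coordinates $(x_1,x_2,x_3)$ of $\mathbb{R}^d$, but we let $\mathcal{G}$ act on $(x_2,x_3,x_4)$.

The IFS is divided into \emph{classes}, each with an integer \emph{height} $\tau$:
\begin{enumerate}
\item[(a)] one class consisting of the maps $\lambda Rx+\tau e_4$ with $R\in\mathcal{R}_1$;
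\item[(b)] for each $j\leq J$, two one-map classes, $\lambda A_jx+\tau e_4$ and $\lambda B_jx+\tau e_4$;
\item[(c)] for each $G\in\mathcal{G}$, a one-map class $\lambda Gx+\tau e_4$;
\item[(d)] for each $i\leq L$, a one-map class $\lambda\Theta_ix+\tau e_4+b_ie_2+\frac18e_3$, where the rotation $\Theta_i$ of $(x_2,x_3,x_4)$ and the small number $b_i$ are chosen in Lemma \ref{arm};
\item[(e)] four classes of maps $\lambda x+\tau e_4+v$, with \emph{digit} $v=(0,0,\xi,a,\zeta)$, where $\zeta$ ranges over $\mathcal{D}^{d-4}$ and $(\xi,a)$ ranges, according to the class, over $\mathcal{D}_1\times\{0\}$, $\mathcal{D}\times\{0\}$, $\mathcal{D}\times\mathcal{D}_2$ or $\mathcal{D}\times\mathcal{D}$;
\item[(f)] two reserved classes, specified in the proof of Theorem \ref{main}.
\end{enumerate}
Let $D=O(1/\eta+\log K)$ be the number of classes. We give the classes distinct heights in $(-D,D)$. The class (c) with $G=I$ gets height $0$, and the reserved classes get the greatest and least heights. As $K$ is large, $D/K$ is as small as we please, so \emph{an error $O(D\lambda)$ is negligible compared with $u$}. Also
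\begin{equation}\label{cluster}
\text{each map in the class of height $\tau$ sends $B(0,D)$ into $B(\tau e_4,\tfrac15)$.}
\end{equation}
For the reserved classes this is a requirement, and it is all that we use about them until the proof of Theorem \ref{main}. The attractor $F$ lies in the union of the balls $B(\tau e_4,\frac15)$.

The visible points will be built in stages. Define $P_1=15$ and
\[
\Delta_n=\lfloor P_n/15\rfloor,\qquad P_{n+1}=P_n+\Delta_n,\qquad E_n=P_n+2\Delta_n,
\]
so that $P_{n+1}/P_n\geq\frac{31}{30}$ and $P_{n+1}/P_n\to\frac{16}{15}$. Let $\epsilon_n=\arcsin\lambda^{P_n}$ and let $U_n$ be the rotation of the $(x_3,x_4)$-plane with
\[
U_ne_3=e_3\cos\epsilon_n-e_4\sin\epsilon_n,\qquad U_ne_4=e_3\sin\epsilon_n+e_4\cos\epsilon_n .
\]
The next lemma realises each of these small tilts by a comparatively short word.

\begin{lma}\label{arm}
We may choose $\Theta_i$ and $b_i=O(D\lambda)$ so that for every $n$ there is a word in the maps {\rm(c)} and {\rm(d)}, called the \emph{$n$th arm}, of length $1\leq\ell_n\leq1+\eta P_n$, whose composition $x\mapsto t_n+\lambda^{\ell_n}\widetilde U_nx$ satisfies
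\[
\|\widetilde U_n-U_n\|\leq\lambda^{3P_n},\qquad\bar t_n=\big(0,\ O(\lambda^{3P_n}),\ \tfrac18+O(D\lambda)\big).
\]
The rotational part of each initial segment of an arm is within $\frac1{20}$ of $I$.
\end{lma}

\begin{proof}
Lemma \ref{approx} gives a word $\mathbf{w}_n$ in the maps (c), of length $O(P_n\log(1/\lambda))$, whose rotational part $W_n$ is within $\frac12\lambda^{3P_n}$ of $U_n^{-1}U_{n+L}$. For $i\leq L$ the $i$th arm is the $i$th map (d). The $(n+L)$th arm is the $n$th arm, followed by $3P_n$ copies of the map $x\mapsto\lambda x$, followed by $\mathbf{w}_n$. Then
\[
\ell_n\leq1+O\big((\tfrac{30}{31})^LP_n\log(1/\lambda)\big)\leq1+\eta P_n,
\]
since $K$ is large.

Fix $i\leq L$ and let $n$ run through $i,i+L,i+2L,\dots$. We have $\widetilde U_n=\Theta_i\Pi_n$, where $\Pi_i=I$ and $\Pi_{n+L}=\Pi_nW_n$. Since
\[
\|U_{n+L}\Pi_{n+L}^{-1}-U_n\Pi_n^{-1}\|=\|U_n^{-1}U_{n+L}-W_n\|\leq\tfrac12\lambda^{3P_n},
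\]
we may define $\Theta_i=\lim U_n\Pi_n^{-1}$, and then $\|\widetilde U_n-U_n\|\leq\lambda^{3P_n}$. The claim about initial segments now follows from Lemma \ref{approx}.

The vectors $t_n$ lie in the span of $e_2,e_3,e_4$ and differ by $O(D\lambda)$ from the translation part of the $i$th map (d). Because of the copies of $x\mapsto\lambda x$, they converge to a limit $t$ with $|t_n-t|=O(D\lambda^{3P_n+1})$. The second coordinate of $t$ is $b_i$ plus a number $O(D\lambda)$ independent of $b_i$. We choose $b_i$ to make it zero.
\end{proof}

Let $T_n$ be the largest integer such that $r_n:=N_n^{-1/2-\eta}\geq\lambda^{E_n-1}$, where $N_n=p^{T_n}$. Then
\begin{equation}\label{tsize}
T_n\leq\eta E_n,\qquad N_n\leq\lambda^{-2E_n},\qquad\lambda^{E_n-1}\leq r_n\leq p\lambda^{E_n-1}.
\end{equation}
From now on $n\geq n_0$, where $n_0$ is large in terms of all the choices made so far; it does not depend on the reserved maps. In particular $T_n+2+\ell_n<\Delta_n$. When $n$ is fixed we drop it from the notation.

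\begin{defn}
For $j\leq J$, the $j$th \emph{programme of stage $n$} is the following sequence of $T+2+E$ classes: the class of $A_j$, then the class {\rm(a)} $T$ times, then the class of $B_j$, then the classes of the $n$th arm, and then one class {\rm(e)} for each \emph{level} $k=\ell,\dots,E-1$, namely that given by
\[
\begin{array}{ll}
\mathcal{D}_1\times\{0\}\text{ if }k<\Delta,\qquad&\mathcal{D}\times\mathcal{D}_2\text{ if }k=P,P+2,\dots,E-2,\\
\mathcal{D}\times\{0\}\text{ if }\Delta\leq k<P,\qquad&\mathcal{D}\times\mathcal{D}\text{ if }k=P+1,P+3,\dots,E-1.
\end{array}
\]
A \emph{stage $n$ map} is a composition of maps taken, from left to right, from the classes of such a programme.
\end{defn}

A stage $n$ map has the form $S=Z\circ\widehat S$, where $Z$ is a homothety of ratio $\lambda^{T+2}$ depending only on the programme, and
\[
\widehat S(x)=R\Big(t+\widetilde U\Big(\sum_{\ell\leq i<E}\lambda^i(\tau_ie_4+v_i)+\lambda^Ex\Big)\Big).
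\]
Here $R\in A_j\mathcal{R}_TB_j$, the $\tau_i$ are the prescribed heights, and the $v_i=(0,0,\xi_i,a_i,\zeta_i)$ are digits. We call $R$ the \emph{spin} of $S$. The spin and the digits may be chosen independently.

The fourth coordinate of a point records how long its coding follows a programme.

\begin{lma}\label{height}
Let $S$ be a stage $n$ map, $x\in S(F)$ and $x'\in F$, and fix a coding of $x'$. If this coding follows the programme of $S$ for exactly $k<P$ letters, then $\frac12\lambda^k\leq|x_4'-x_4|\leq3D\lambda^k$. If it does so for at least $P$ letters, then $|x_4'-x_4|\leq3D\lambda^P$.
\end{lma}

\begin{proof}
Let $k\leq P$. Any composition of maps from the first $k$ classes of the programme sends $f$ to a point with fourth coordinate
\[
\beta+\lambda^k(Wf)_4+O(\lambda^{P+2}),
\]
where $\beta$ and the rotation $W$ depend only on the programme and $k$, and $\|W-I\|\leq\frac1{20}$. Indeed, the rotations in (a) and (b) preserve the fourth coordinate, and the arm involves no choices. The digits that occur have $a_i=0$, so $(\widetilde Uv_i)_4=O(\lambda^P)$. This gives both upper bounds. If the codings of $f,f'\in F$ begin in different classes, then by (\ref{cluster}) $f'-f$ is within $\frac25$ of a non-zero integer multiple of $e_4$. Hence $|(W(f'-f))_4|\geq\frac{19}{20}-\frac25$, which gives the lower bound.
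\end{proof}

To read off the digits of a point we use the map
\[
\Lambda(x)=U^{-1}(0,0,|\bar x|,x_4,\dots,x_d).
\]
It is $1$-Lipschitz and is unaffected by spins. Its important coordinates are
\[
\Lambda_3(x)=|\bar x|\cos\epsilon-x_4\sin\epsilon,\qquad\Lambda_4(x)=|\bar x|\sin\epsilon+x_4\cos\epsilon .
\]
The level sets of $\Lambda_4$ are the cones mentioned in Section 2.

\begin{lma}\label{coords}
Fix a programme of stage $n$.

{\rm(i)} Let $\ell\leq k\leq E$, let
\begin{equation}\label{form}
x=R\Big(t+\widetilde U\Big(\sum_{\ell\leq i<k}\lambda^i(\tau_ie_4+v_i)+\lambda^kf\Big)\Big),\qquad f\in F,
\end{equation}
and let $x'$ be given in the same way by $R',v_i',f'$. Then $|\bar x|=\frac18+O(D\lambda)$, $\bar x/|\bar x|=Re_3+O(\lambda^k)$, and for $3\leq m\leq d$
\begin{equation}\label{diff}
\Lambda_m(x')-\Lambda_m(x)=\sum_{\ell\leq i<k}\lambda^i(v_i'-v_i)_m+\lambda^k(f'-f)_m+O(\lambda^{2k}).
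\end{equation}
If the $m$th coordinates of the digits first differ at level $i<k$, then
\begin{equation}\label{first}
\Lambda_m(x')-\Lambda_m(x)=\lambda^i\big((v_i'-v_i)_m+O(D\lambda)\big).
\end{equation}

{\rm(ii)} Let $S,S'$ be stage maps with this programme, let $0\leq k\leq E$, and suppose that $\mathrm{dist}(\widehat S(F),\widehat S'(F))\leq\frac13K\lambda^k$. Then their digits agree at all levels below $k$, and their spins satisfy $|Re_3-R'e_3|=O(K\lambda^k)$. If $k=E$ and $R$ is isolated, then $S=S'$.
\end{lma}

\begin{proof}
(i) Replacing $\widetilde U$ by $U$ moves $y=R^{-1}x$ by at most $\lambda^{3P}\leq\lambda^{2k}$. By Lemma \ref{arm} and (\ref{cluster}), $y_1,y_2=O(\lambda^k)$ and $y_3=\frac18+O(D\lambda)$, so $|\bar x|=y_3+O(\lambda^{2k})$. Thus $\Lambda_m(x)=(U^{-1}y)_m+O(\lambda^{2k})$ for $m\geq3$, which gives (\ref{diff}). For (\ref{first}), apply (\ref{diff}) with $i+1$ in place of $k$.

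(ii) Take points of the two sets at distance at most $\frac13K\lambda^k$. If the digits first differed at a level $i<k$, then by (\ref{first}) their distance would be at least $\frac12u\lambda^i\geq\frac12K\lambda^k$. The estimate for the spins follows from (i). When $k=E$ it gives $|Re_3-R'e_3|<\lambda^{E-1}\leq r$, so $R'=R$ if $R$ is isolated.
\end{proof}

We next select, for a nearly horizontal direction, the pieces at which that direction is nearly tangent to the cones. Put $c=2/\sqrt5$, so that $4(1-c^2)=c^2$.

\begin{defn}
A vector $\theta\in\mathbb{R}^d$ is \emph{$n$-admissible} if
\[
|\bar\theta|^2+\theta_4^2=1,\qquad|\theta|\leq2,\qquad|\theta_4+c\lambda^{P_n}|\leq\lambda^{P_n+1}.
\]
\end{defn}

For such $\theta$, consider
\begin{equation}\label{band}
\Gamma=\big\{\nu\in S^2:\ |\lambda^P\,\bar\theta\cdot\nu+\theta_4\cos\epsilon+c\lambda^{P+\Delta}|\leq\tfrac12\lambda^{P+\Delta+1}\big\}.
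\end{equation}
On $\Gamma$ we have $\bar\theta\cdot\nu=c+O(\lambda)$. So $\Gamma$ is a band, bounded away from its poles, of width $\lambda^{\Delta+1}/|\bar\theta|$. This exceeds $N^{-1/10}$, by (\ref{tsize}) and since $E\geq17\Delta$. Choose $j$ for $\Gamma$ by Lemma \ref{isolated}. Let $\mathcal{S}_n(\theta)$ be the set of all stage $n$ maps with the $j$th programme whose spin $R$ is isolated and has $Re_3\in\Gamma$.

For $S\in\mathcal{S}_n(\theta)$, the map $S^{-1}$ turns the direction $\theta$ into $\theta^S=(R\widetilde U)^{-1}\theta$. Since
\begin{equation}\label{next}
\theta^S_4=\theta\cdot R\widetilde Ue_4=\lambda^P\,\bar\theta\cdot Re_3+\theta_4\cos\epsilon+O(\lambda^{3P}),
\end{equation}
and $R\widetilde U$ acts only on the first four coordinates, $\theta^S$ is $(n+1)$-admissible.

The following lemma is the heart of the proof: a selected piece is not obscured by any other part of $F$. The perturbation $\phi$ is needed only for Theorem \ref{points}.

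\begin{lma}\label{key}
Let $\theta$ be $n$-admissible, let $S\in\mathcal{S}_n(\theta)$, and let $x\in S(S^*(F))$ for some stage $n+1$ map $S^*$. If $|\phi-\theta|\leq\lambda^{2P}$, $h\geq0$ and $x'=x+h\phi\in F$, then $x'\in S(F)$.
\end{lma}

\begin{proof}
Fix a coding of $x'$. We have $h\leq3D$ and $|\phi_4|\leq\lambda^P$, so $|x_4'-x_4|<\frac12\lambda^{P-1}$. By Lemma \ref{height} the coding follows the programme of $S$ for at least $P$ letters, and so beyond the end of the arm. Let $k\geq\ell$ be the first level at which it leaves the programme, with $k=E$ if there is none. Apply $Z^{-1}$, keeping the names $x$, $x'$ and $h$. Then $x$ and $x'$ have the form (\ref{form}). We compute
\[
X=\Lambda_3(x')-\Lambda_3(x),\qquad Y=\Lambda_4(x')-\Lambda_4(x)
\]
in two ways.

\medskip
\noindent\emph{From the line.} Let $\gamma=\bar\phi\cdot\bar x/|\bar x|$. By Lemma \ref{coords}(i), $\gamma=\bar\theta\cdot Re_3+O(\lambda^E)$, so (\ref{band}) gives
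\[
\gamma=c+O(\lambda),\qquad\lambda^P\gamma+\phi_4\cos\epsilon=-c\lambda^{P+\Delta}(1+O(\lambda)).
\]
By convexity $|\bar x'|-|\bar x|\geq\gamma h$, so $X\geq h/2$. By (\ref{diff}) $X=O(D\lambda)$, and hence $h=O(D\lambda)$. Since $|\bar x|=\frac18+O(D\lambda)$ and $4(1-c^2)=c^2$, Taylor's theorem gives
\[
|\bar x'|-|\bar x|=\gamma h+\frac{|\bar\phi|^2-\gamma^2}{2|\bar x|}h^2+O(h^3)=\gamma h+c^2h^2(1+O(D\lambda)).
\]
Therefore $X=ch(1+O(D\lambda))$ and
\begin{equation}\label{parabola}
Y=\lambda^PX^2(1+O(D\lambda))-\lambda^{P+\Delta}X(1+O(D\lambda)).
\end{equation}

\medskip
\noindent\emph{From the digits.} The intervals
\[
I_i=[\tfrac12K\lambda^{i+1},\,2K^{-1}\lambda^i],\qquad I_i'=[\tfrac14\lambda^i,\,4D\lambda^i]\qquad(i\geq0)
\]
are pairwise disjoint. There are three possibilities.
\begin{enumerate}
\item[(A)] The digits $a_i,a_i'$ first differ at a level $i<k$. By (\ref{first}), $Y=\lambda^i(a_i'-a_i+O(D\lambda))$, so $|Y|\in I_i$.
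\item[(B)] They agree below $k$, and $k<E$. Then the codings of $f$ and $f'$ begin in different classes, so $|Y|\in I_k'$ by (\ref{cluster}) and (\ref{diff}).
\item[(C)] They agree below $k$, and $k=E$. Then $Y=\lambda^E(f_4'-f_4)+O(\lambda^{2E})$, with $f\in S^*(F)$. By Lemma \ref{height} at stage $n+1$, either $|Y|$ lies in some $I_i'$ or $|Y|\leq4D\lambda^{E+P+\Delta}$.
\end{enumerate}
Consequently
\begin{equation}\label{forced}
\text{if $|Y|\in I_i$ and $i<E+P+\Delta$, then (A) holds with this $i$.}
\end{equation}

We claim that $\xi_j=\xi_j'$ for all $j<k$. If not, let $j$ be the first level at which they differ. Then $X=\lambda^j(\xi_j'-\xi_j+O(D\lambda))$, and $\xi_j'>\xi_j$ because $X\geq0$.

\medskip
\noindent Case 1: $j<\Delta$. Here $\xi_j'-\xi_j=m\sqrt u$ for an integer $1\leq m<M$. The last term of (\ref{parabola}) is $O(\lambda^{P+2j+1})$, so
\[
Y=\lambda^{P+2j}\big(um^2+O(D\lambda)\big)\in I_{P+2j}.
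\]
By (\ref{forced}), $a_i'-a_i=um^2+O(D\lambda)$ for $i=P+2j$. Both digits belong to $\mathcal{D}_2=uQ$, and the error is smaller than $u$. So two elements of $Q$ differ by $m^2$, contrary to Lemma \ref{squares}.

\medskip
\noindent Case 2: $j\geq\Delta$. Here $u\leq\xi_j'-\xi_j\leq1/K$, so $X=O(\lambda^\Delta/K)$ and the last term of (\ref{parabola}) dominates:
\[
|Y|=\lambda^{P+\Delta}X(1+O(1/K))\in I_{P+\Delta+j}.
\]
As $j<E$, (\ref{forced}) gives $P+\Delta+j<k$. This is impossible, since $P+\Delta+j\geq E$.

\medskip
This proves the claim. Hence $X=O(D\lambda^k)$ by (\ref{diff}), and $|Y|<\frac14\lambda^k$ by (\ref{parabola}), which excludes (A) and (B). So $k=E$, that is, $x'\in\widehat S'(F)$ for a stage map $S'$ with the same programme as $S$. Also $|x'-x|=O(h)=O(D\lambda^E)$. The spin of $S$ is isolated, so $S'=S$ by Lemma \ref{coords}(ii).
\end{proof}

It remains to show that the selected pieces are numerous and well spread.

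\begin{lma}\label{count}
Let $\theta$ be $n$-admissible and $0\leq k\leq E$. The proportion of $S\in\mathcal{S}_n(\theta)$ for which $\widehat S(F)$ meets a given set of diameter at most $\lambda^k$ is at most $\lambda^{(d-1)k+g(k)-O(\eta P)}$, where
\[
g(k)=-\tfrac32\min\{k,\Delta\}+\tfrac{1+s}2\max\{k-P,0\}.
\]
\end{lma}

\begin{proof}
By Lemma \ref{coords}(ii), the maps in question have the same digits at all levels below $k$. The sets $\mathcal{D},\mathcal{D}_1,\mathcal{D}_2$ have $M^2,M,M^{2s}$ elements, where $M^2=\lambda^{-1/(1+\eta)}$, and $\ell=O(\eta P)$. So the proportion of digit sequences allowed is at most $\lambda$ to the power
\[
(d-3)k-\tfrac12\min\{k,\Delta\}+\tfrac{1+s}2\max\{k-P,0\}-O(\eta P).
\]
The points $Re_3$ in question are $r$-separated and lie in the intersection of $\Gamma$ with a cap of radius $O(K\lambda^k)$. By (\ref{tsize}) there are at most $C\lambda^k\min\{\lambda^k,\lambda^\Delta\}r^{-2}$ of them, with $C$ independent of $n$. The total number of selected spins is at least $\lambda^{\Delta+1}N/32$, and $r^{-2}N^{-1}=N^{2\eta}\leq\lambda^{-4\eta E}$. As $n$ is large, the proportion of spins allowed is at most $\lambda^{2k-\min\{k,\Delta\}-O(\eta P)}$. Multiplying the two proportions gives the result.
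\end{proof}

Note that $g(E)=(s-\frac12)\Delta$ and $g(k)\geq-\frac32\Delta$. Each stage thus yields a net gain, and the gains from earlier stages will outweigh the temporary loss within the current one.

\begin{lma}\label{dimension}
If $\theta$ is $n_0$-admissible then $\dim_HV_\theta F\geq d-1+\frac1{200}$.
\end{lma}

\begin{proof}
Put $\theta^{(n_0)}=\theta$. For $n=n_0,n_0+1,\dots$ in turn, choose $S_n$ uniformly at random from $\mathcal{S}_n(\theta^{(n)})$ and put $\theta^{(n+1)}=(\theta^{(n)})^{S_n}$. The sets $F_n=S_{n_0}\circ\cdots\circ S_{n-1}(F)$ decrease to a point $x\in F$; let $\mu$ be its distribution. Suppose that $x'=x+h\theta\in F$ with $h\geq0$. If $x'\in F_n$, then Lemma \ref{key}, applied to the preimages of $x$ and $x'$ under $S_{n_0}\circ\cdots\circ S_{n-1}$, shows that $x'\in F_{n+1}$. By induction $x'=x$. Thus every such $x$ lies in $V_\theta F$.

The set $F_n$ is a copy of $F$ at scale $\lambda^{m_n}$, where $m_n=\sum_{n_0\leq i<n}(T_i+2+E_i)$. Since $\sum_{i\leq n}P_i=(16+o(1))P_n$ and $E_i\leq\frac{17}{15}P_i$, and $\eta$ is small, we have $m_{n+1}\leq19P_n$ for large $n$. Also $\sum_{n_0\leq i<n}\Delta_i=P_n-P_{n_0}$. Lemma \ref{count} with $k=E$ therefore shows that, for large $n$, each possible choice of $S_{n_0},\dots,S_{n-1}$ has probability at most
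\[
\lambda^{(d-1)m_n+(s-1/2)P_n-O(\eta P_n)}.
\]

Let $\mathcal{B}$ be a ball of diameter $\lambda^m$, where $m$ is a large integer and $m_n\leq m<m_{n+1}$. By Lemma \ref{coords}(ii), it meets $F_n$ for at most one of these choices. If $k=m-m_n-T_n-2\geq0$ we apply Lemma \ref{count} to the choice of $S_n$, and otherwise we bound the conditional probability by $1$. Since $T_n+2=O(\eta P_n)$ and $\frac32\Delta_n\leq\frac1{10}P_n$, in both cases
\[
\mu(\mathcal{B})\leq\lambda^{(d-1)m+(s-3/5)P_n-O(\eta P_n)}.
\]
Now $s-\frac35>0.115$ and $\eta$ is small, so the exponent is at least $(d-1)m+\frac1{10}P_n\geq(d-1+\frac1{200})m$. The mass distribution principle, see \cite{falconer}, completes the proof.
\end{proof}

Finally we use the reserved classes to turn an arbitrary direction into an admissible one.

\begin{proof}[Proof of Theorem \ref{main}]
There is a non-empty open set $\Omega\subset S^{d-1}$ consisting of positive multiples of $n_0$-admissible vectors of length less than $\frac32$. By compactness there are finitely many distinct unit vectors $w_i$, and rotations $O_i$ of $\mathbb{R}^d$, such that the open sets
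\[
\Omega_i=\{\theta\in O_i\Omega:\theta\cdot w_i>\tfrac12\}
\]
cover $S^{d-1}$. Let $\delta$ be the least distance between the points $w_i/10$, and take $0<\rho<\delta/(6D)$. The reserved class of height $\tau$ consists of the maps
\[
x\mapsto\rho O_ix+\tau e_4+w_i/10 .
\]
These satisfy (\ref{cluster}), and $F$ is now fully defined.

Let $\theta\in\Omega_i$ with $\theta_4\geq-1/(10D)$, and let $S$ be the $i$th map of the upper reserved class, whose height we call $\tau$. For $h\geq0$ the point $w_i/10+h\theta$ has length at least $\frac1{10}+\frac h2$. So its distance from every other $w_j/10$ is at least $\max\{h/2,\delta-h\}\geq\delta/3>2\rho D$. Hence a half-line from $S(F)$ in direction $\theta$ misses the images of $F$ under the other maps of this class. While in $B(0,D)$ the half-line has $x_4\geq\tau-\frac25$, so by (\ref{cluster}) it misses the images under all other classes too. Therefore
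\[
V_\theta F\supset S\big(V_{O_i^{-1}\theta}F\big),
\]
and Lemma \ref{dimension} applies. For $\theta_4\leq1/(10D)$ we use the lower reserved class in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
If $|z|$ is large, the unit vectors pointing from points of $B(0,D)$ to $z$ lie in a single $\Omega_i$ and within $1/(10D)$ of one another. By the previous proof there is a reserved map $S$ with $V^zF\supset S(V^yF)$, where $y=S^{-1}(z)$ satisfies $y/|y|\in\Omega$ and $|y|\geq\lambda^{-3P_{n_0}}$.

Repeat the proof of Lemma \ref{dimension} with $y^{(n_0)}=y$ and $y^{(n+1)}=S_n^{-1}(y^{(n)})$, taking $\theta^{(n)}$ to be the positive multiple of $y^{(n)}$ whose first four coordinates form a unit vector. Since $E_n>3\Delta_n$, induction gives $|y^{(n)}|\geq\lambda^{-3P_n}$, and so
\[
\theta^{(n+1)}=(\theta^{(n)})^{S_n}+O(D\lambda^{3P_n}).
\]
These errors have sum less than $\frac12$, so the lengths stay below $2$. By (\ref{next}) and the factor $\frac12$ in (\ref{band}), $\theta^{(n+1)}$ is $(n+1)$-admissible. The direction from any point of $F$ to $y^{(n)}$ is that of a vector $\phi$ with $|\phi-\theta^{(n)}|\leq\lambda^{2P_n}$, so Lemma \ref{key} shows that the points constructed lie in $V^yF$. The estimate for $\mu$ is unchanged.
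\end{proof}

\section{Examples and remaining cases}

The freedom in the reserved classes gives further examples. Take a cube inside $B(\tau e_4,\frac1{30})$, where $\tau$ is the height of a reserved class, and add to that class the homotheties onto the cells of a sufficiently fine subdivision of the cube. The new maps send $B(0,D)$ into $B(\tau e_4,\frac1{20})$, which the half-lines in the proof of Theorem \ref{main} avoid, and the attractor now contains the cube. So the set in Theorems \ref{main} and \ref{points} may be taken to have non-empty interior, and then so do all of its projections.

We have not optimised the constant $\frac1{200}$; by \cite{hjl} it cannot be replaced by anything greater than $\frac12$.

The construction has two limitations. It needs a group of rotations of exponential growth which fixes an axis, and so says nothing about $d=2$ or $d=3$. It also depends on the overlaps within the class (a), which is how finitely many similarities come to imitate a curved surface. We therefore do not decide Conjecture \ref{conj} for sets satisfying the open set condition.

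\end{document}
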